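\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\numberwithin{equation}{section}

\begin{document}
\title{Classification of tetrahedral networks and application to three-dimensional crystallization for Tersoff's silicon and germanium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the ground states, among all configurations of $\R^3$, of Tersoff's interatomic potentials for silicon and germanium with their published parameters. The minimal energy per atom is that of diamond, and the periodic minimizers are exactly the periodic stackings of diamond bilayers. The minimal energy of $N$ atoms exceeds the bulk value by a term of exact order $N^{2/3}$, and all but $O(N^{2/3})$ atoms of a minimizer have a crystalline neighbourhood. The proof combines two results. The first is geometric: if the close neighbours of every point of a set form a regular tetrahedron of fixed size, then the set is a stacking of diamond bilayers. The second is a sharp inequality for the bond-order energy of an atom with any number of neighbours. We also prove crystallization into diamond for truncated Lennard-Jones type and Stillinger-Weber potentials with a sufficiently strong angular term.
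\end{abstract}

\section{Introduction and main results}

At low temperature most solids are crystals. The crystallization problem asks to deduce this from the interaction between the atoms, without assuming any structure \cite{BL}. One would like to solve it in dimension three, and for the potentials that are actually used to model materials.

\medskip

A first step is to minimize the energy among Bravais lattices. B\'etermin \cite{Bet} studied the planar Lennard-Jones energy in this way, and his conjectured phase diagram was proved by Luo and Wei \cite{LW2}, who have also treated three-dimensional lattices \cite{LW3}. Among all planar configurations, crystallization is known for narrow wells \cite{HR,Theil}, for wells combined with an angular term \cite{ELi,MS,MPS} and, at fixed density, for completely monotone potentials \cite{OAI}. The effect of an angular term is one of the questions raised in \cite{Bet}.

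\medskip

Much less is known among all configurations of $\R^3$. S\"ut\H{o} \cite{Suto} treated certain potentials with compactly supported Fourier transform. The closest work to ours is that of Flatley and Theil \cite{FT}, who proved face-centred cubic crystallization for a class of two- and three-body potentials satisfying assumptions designed for the proof. To our knowledge, no three-dimensional crystallization theorem was available for an empirical potential with its published parameters.

\medskip

In this paper, we prove such a theorem for Tersoff's potential \cite{Tersoff}, a standard model of covalent solids. The energy of a finite set $X\subset\R^3$ is $E(X)=\sum_{x\in X}E_x$. If $r_j$ and $u_j\in\mathbb S^2$ are the distances and the directions from $x$ to the other points of $X$, then
\begin{equation}\label{Ters}
E_x=\frac12\sum_j f(r_j)\left(Ae^{-\lambda r_j}-b_jBe^{-\mu r_j}\right),\qquad b_j=\left(1+\beta^n\zeta_j^n\right)^{-1/(2n)},
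\end{equation}
where
$$
\zeta_j=\sum_{k\neq j}f(r_k)\left(1+\frac{c^2}{d^2}-\frac{c^2}{d^2+(u_j\cdot u_k-h)^2}\right).
$$
The cutoff $f$ equals $1$ on $[0,R]$, $\frac12+\frac12\cos\frac{\pi(r-R)}{S-R}$ on $[R,S]$, and $0$ beyond $S$. The parameters are given in Table \ref{param}.

\begin{table}[!h]
\centering\small
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
 & $A$ & $B$ & $\lambda$ & $\mu$ & $R$ & $S$\\ \hline
Si & 1830.8 & 471.18 & 2.4799 & 1.7322 & 2.7 & 3.0\\
Ge & 1769 & 419.23 & 2.4451 & 1.7047 & 2.8 & 3.1\\ \hline
\end{tabular}

\smallskip
\begin{tabular}{|c|c|c|c|c|c|}
\hline
 & $\beta$ & $n$ & $c$ & $d$ & $h$\\ \hline
Si & $1.1\cdot10^{-6}$ & 0.78734 & 100390 & 16.217 & $-0.59825$\\
Ge & $9.0166\cdot10^{-7}$ & 0.75627 & 106430 & 15.652 & $-0.43884$\\ \hline
\end{tabular}
\caption{The parameters of \cite{Tersoff}. Energies are in eV and lengths in \AA.}
\label{param}
\end{table}

The expected ground states are not Bravais lattices. They are the \emph{diamond polytypes}: cubic diamond, lonsdaleite and the other stackings of the same bilayer (Definition \ref{defpoly}). A point $x\in X$ is called \emph{$(\varepsilon,L)$-crystalline} if $X$ agrees with a polytype in the ball $B(x,L)$, up to displacements of size $\varepsilon$ (Definition \ref{defcryst}). Our main result is the following.

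\begin{thm}[See Section \ref{secTers}]\label{main}
Let $E$ be Tersoff's energy for silicon or germanium, and let $\ell$ and $e_*$ be given by \eqref{elle}, so that
$$
(\ell,e_*)\approx(2.352,-4.630)\ \text{ for Si},\qquad(\ell,e_*)\approx(2.449,-3.851)\ \text{ for Ge}.
$$
Then $E_x=e_*$ at every point of a polytype of bond length $\ell$. For any $\varepsilon,L>0$ there exists $\gamma>0$ such that every finite set $X\subset\R^3$ satisfies
\begin{equation}\label{coer}
E(X)\geq e_*\,\#X+\gamma\,\#\{x\in X:\ x\text{ is not $(\varepsilon,L)$-crystalline}\}.
\end{equation}
\end{thm}

\begin{corollary}\label{cor}
For these two energies:
\begin{enumerate}
\item every periodic configuration has energy per atom at least $e_*$, with equality if and only if it is a polytype of bond length $\ell$;
\item there exist $C_1,C_2>0$ such that, for all $N\geq1$,
$$C_1N^{2/3}\leq\inf_{\#X=N}E(X)-e_*N\leq C_2N^{2/3};$$
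\item if $\#X_N=N$ and $E(X_N)\leq e_*N+O(N^{2/3})$, then for any $\varepsilon,L$, all but $O(N^{2/3})$ points of $X_N$ are $(\varepsilon,L)$-crystalline.
\end{enumerate}
\end{corollary}

There are two difficulties. First, the model has no small parameter. An atom with five or six neighbours can be almost as well bound as an atom with four, and the bond order $b_j$ is a nonlinear function of all the neighbours. Second, the energy does not see rotations around a bond. Even if every atom has a perfect tetrahedral environment, the torsion angles are a priori free, and nothing in \eqref{Ters} visibly excludes a chiral or an amorphous network. The second difficulty is resolved by a purely geometric statement.

\begin{thm}[See Section \ref{secgeom}]\label{geom}
Let $X\subset\R^3$ be nonempty. Assume that, for any $x\in X$, the set
$$T(x):=\{y-x:\ y\in X,\ 0<|y-x|<5/4\}$$
consists of four unit vectors forming a regular tetrahedron. Then $X$ is a polytype of bond length $1$.
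\end{thm}

This is a four-neighbour analogue of Fejes T\'oth's twelve-neighbour conjecture, proved by Hales \cite{Hales}. The earlier characterizations of diamond that we know assume periodicity and symmetry \cite{Sunada,PS}. For numerical searches among tetrahedral structures, see \cite{MPN}.

\medskip

Theorem \ref{geom} also applies to energies of the form $E(X)=\sum_xE_x$ with
\begin{equation}\label{SW}
E_x=\frac12\sum_jV(r_j)+K\sum_{j<k}\chi(r_j)\chi(r_k)W(u_j\cdot u_k).
\end{equation}
We assume that, for some $\ell>0$ and $\frac54\ell<a<\sqrt{8/3}\,\ell$:
\begin{itemize}
\item $V$ is continuous on $(0,\infty)$, vanishes on $[a,\infty)$, attains its minimum $-1$ only at $\ell$, and $r^3V(r)\to+\infty$ as $r\to0$;
\item $\chi$ vanishes on $[a,\infty)$, and $\inf_{(0,r)}\chi>0$ for any $r<a$;
\item $W\geq0$ is continuous on $[-1,1]$ and vanishes exactly at $-1/3$.
\end{itemize}
These assumptions hold for the functions of Stillinger and Weber \cite{SW}, for which $\ell=2^{1/6}$ and $a=1.8$. They allow $V$ to be any normalized Lennard-Jones type potential that is cut off continuously between $\ell$ and $a$. The well does not have to be narrow.

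\begin{thm}[See Section \ref{secSW}]\label{thSW}
There exists $K_0$ such that, for any $K\geq K_0$, the conclusions of Theorem \ref{main} and Corollary \ref{cor} hold for the energy \eqref{SW}, with $e_*=-2$.
\end{thm}

\begin{remark}
These energies give the same value to all the polytypes, so they cannot select a stacking. An arbitrarily small term can. Every polytype other than cubic diamond contains two points at distance $5\ell/3$, and cubic diamond does not. If we add a nonnegative pair potential which is positive at $5\ell/3$ and supported close to it, then cubic diamond is the unique periodic minimizer up to isometry.
\end{remark}

\begin{remark}
Our results concern zero temperature and zero pressure. The constant $K_0$ is not explicit, so we do not settle the value $K=21$ chosen in \cite{SW}. We also say nothing about the three-dimensional Lennard-Jones potential without an angular term.
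\end{remark}

\textbf{Plan of the paper:} Section \ref{secdef} contains the definitions. In Section \ref{secgeom} we prove Theorem \ref{geom} and a stable version of it. Theorem \ref{thSW} is proved in Section \ref{secSW}. Section \ref{secTers} treats Tersoff's energy and ends with the proof of Corollary \ref{cor}. The only numerical input is the evaluation of elementary functions at the points listed in the text.

\section{Polytypes, networks and torsion angles}\label{secdef}

\subsection{Polytypes and crystalline points}

Let $\mathbf e=(0,0,1)$ and let $\Lambda=\sqrt{8/3}\,\left[\Z(1,0,0)\oplus\Z(1/2,\sqrt3/2,0)\right]$. The point $\mathbf w=(0,\sqrt8/3,0)$ is the centre of a triangle of $\Lambda$.

\begin{defi}[Polytype]\label{defpoly}
Given $\sigma:\Z\to\{-1,1\}$, let $\xi_0=0$ and $\xi_{k+1}=\xi_k+\sigma_k\mathbf w+\frac43\mathbf e$ for $k\in\Z$. A polytype of bond length $\ell$ is a set congruent to
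$$
\ell\,\bigcup_{k\in\Z}\big[(\xi_k+\Lambda)\cup(\xi_k+\mathbf e+\Lambda)\big].
$$
A constant $\sigma$ gives cubic diamond and an alternating $\sigma$ gives lonsdaleite.
\end{defi}

Every point of a polytype has four neighbours at distance $\ell$, which form a regular tetrahedron. All the other points are at distance at least $\sqrt{8/3}\,\ell$.

\begin{defi}[Regular and crystalline points]\label{defcryst}
Fix $\ell>0$ and let $x\in X\subset\R^3$.
\begin{enumerate}
\item For $0<\delta\leq\ell/10$, the point $x$ is $\delta$-regular if exactly four other points of $X$ lie at distance less than $5\ell/4$ from it, and they are within $\delta$ of the four vertices of a regular tetrahedron of centre $x$ and circumradius $\ell$.
\item The point $x$ is $(\varepsilon,L)$-crystalline if there exist a polytype $Y$ of bond length $\ell$ and a bijection from a subset of $X$ containing $X\cap B(x,L)$ onto a subset of $Y$ containing $Y\cap B(x,L)$ which moves each point by at most $\varepsilon$.
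\end{enumerate}
\end{defi}

A periodic configuration is a finite union of translates of a Bravais lattice of rank three. Its energy per atom is the average of $E_x$ over one period.

\subsection{Tetrahedral networks and torsion angles}

A set satisfying the hypothesis of Theorem \ref{geom} is called a \emph{tetrahedral network}. Two of its points are \emph{bonded} if their distance is $1$. All paths follow bonds and do not backtrack.

Let $x_0,\dots,x_5$ be a path. For $i=1,2,3$, let $\theta_i$ be the signed dihedral angle of $(x_{i-1},x_i,x_{i+1},x_{i+2})$. Write $\R^3=\mathbb C\times\R$ and $\rho=\sqrt8/3$. After a rigid motion,
\begin{equation}\label{coord}
\begin{aligned}
&x_0=\big(\overline{z(\theta_1)},\eta(\theta_1)\big),&&x_1=(\rho,-\tfrac13),&&x_2=(0,0),\\
&x_3=(0,1),&&x_4=(\rho e^{i\theta_2},\tfrac43),&&x_5=\big(e^{i\theta_2}z(\theta_3),1-\eta(\theta_3)\big),
\end{aligned}
\end{equation}
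where
$$
z(\theta)=\rho\left(\frac{4+\cos\theta}{3}+i\sin\theta\right),\qquad\eta(\theta)=\frac{8\cos\theta-4}{9},\qquad|z|^2+\eta^2=\frac83.
$$
It follows that
\begin{align}
&|x_1-x_3|^2=\tfrac83,\qquad|x_1-x_4|^2\geq\tfrac{25}9>\tfrac83,\label{short}\\
&|x_0-x_4|^2=\tfrac{16}{27}\left(11-4\cos\theta_1-4\cos\theta_2-\cos\theta_1\cos\theta_2+3\sin\theta_1\sin\theta_2\right).\label{four}
\end{align}

The class of $\theta_2$ modulo $120^\circ$ depends only on the bond $x_2x_3$. We call it the \emph{torsion} of this bond. For each of the three choices of $x_1$, the three choices of $x_4$ realize the three representatives of the torsion modulo $360^\circ$.

A bond from $x$ to $x+u$ is \emph{staggered} if its torsion is $60^\circ$, which means that $T(x+u)=-T(x)$. It is \emph{eclipsed} if its torsion is $0$, which means that $T(x+u)$ is the mirror image of $T(x)$ in $u^\perp$.

\section{Classification of the tetrahedral networks}\label{secgeom}

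\subsection{A gap in the distances}

\begin{lemma}\label{descent}
Let $T,T'$ be regular tetrahedra of unit vectors, $\nu$ a unit vector and $r\geq5/4$. There exist $u\in T\cup\{0\}$ and $v\in T'\cup\{0\}$ such that $|r\nu+v-u|<r$.
\end{lemma}
\begin{proof}
Put $a=u\cdot\nu$ for $u\in T$ and $b=-v\cdot\nu$ for $v\in T'$. If one of these numbers exceeds $2/5$, the corresponding vector alone decreases the distance. So we assume that they are all at most $2/5$.

The four values of $a$ have sum $0$ and sum of squares $4/3$, and so do those of $b$. Thus $\sum(1+a)(a-\frac13)=0$, and we can fix $u\in T$ with $a\geq1/3$. Order the values of $b$ as $b_1\geq\dots\geq b_4$. Since $0\leq b_1+b_2\leq4/5$ and $b_1^2,b_2^2\leq4/25$,
$$
b_3=-\frac{b_1+b_2}2+\sqrt{\frac23-\frac{b_1^2+b_2^2}{2}-\frac{(b_1+b_2)^2}4}\geq-\frac25+\sqrt{\frac{26}{75}}>0.188.
$$
Project the three vectors of $T'$ corresponding to $b_1,b_2,b_3$ onto $\nu^\perp$. The cosine of the angle between two of the projections is
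$$
-\frac{1/3+b_ib_j}{\sqrt{(1-b_i^2)(1-b_j^2)}}\in\left[-\frac{37}{63},-\frac13\right].
$$
The three angles are obtuse, so they add up to $360^\circ$. Hence one of the three projections makes an angle $\Delta$ with the projection of $u$ such that $\cos\Delta\geq\sqrt{13/63}>0.454$. For the corresponding $v$,
$$
\tfrac12\left(|r\nu+v-u|^2-r^2\right)\leq1-\tfrac54(a+b)+ab-0.454\sqrt{(1-a^2)(1-b^2)}.
$$
The right side decreases in each variable on $[0,2/5]^2$. At $(1/3,0.188)$ it is less than $-0.009$.
\end{proof}

\begin{prop}\label{gap}
A tetrahedral network is connected, and two distinct points of it which are not bonded are at distance at least $\sqrt{8/3}$.
\end{prop}
\begin{proof}
By compactness, the decrease in Lemma \ref{descent} is bounded below when $r$ stays bounded. Suppose that $x\neq y$ are not bonded and $|x-y|<\sqrt{8/3}$. Then $|x-y|\geq5/4$, and by \eqref{short} their graph distance is at least $4$. The lemma, applied to $T(x)$ and $T(y)$, gives a closer pair $x+u,y+v$ of points of the network. Its graph distance is at least $2$, so the two points are again distinct and not bonded. We can repeat this step forever, which is absurd. The same descent excludes pairs of points in different components.
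\end{proof}

\subsection{The torsion angles}

For $|\theta|<180^\circ$ we use the variable $s(\theta)=\sqrt3\tan(\theta/2)$, so that $s(\pm60^\circ)=\pm1$. Let
$$Q(s,t):=3s^2t^2+5s^2+5t^2+8st-5.$$

\begin{lemma}\label{lemQ}
For any path $x_0,\dots,x_4$ with $|\theta_1|,|\theta_2|<180^\circ$, we have $Q(s(\theta_1),s(\theta_2))\geq0$, with equality if and only if $|x_0-x_4|^2=8/3$.
\end{lemma}
\begin{proof}
Since $\sin^2\theta\leq2(1-\cos\theta)$, the bracket in \eqref{four} is at least $2$. Hence $|x_0-x_4|>1$, and Proposition \ref{gap} gives $|x_0-x_4|^2\geq8/3$. By the half-angle formulas, \eqref{four} reads
$$|x_0-x_4|^2-\tfrac83=\tfrac8{27}\cos^2(\theta_1/2)\cos^2(\theta_2/2)\,Q(s(\theta_1),s(\theta_2)).\qedhere$$
\end{proof}

\begin{prop}\label{tors}
Every bond of a tetrahedral network is staggered or eclipsed. Two eclipsed bonds never share an endpoint.
\end{prop}
\begin{proof}
\emph{Step 1: a dichotomy.} The function $Q(s,-t)$ is strictly convex in each variable. Its values at the corners of $[0,1]^2$ are $-5$ at the origin and $0$ at the other three. Represent the torsions of two adjacent bonds by angles in $[-60^\circ,60^\circ]$, with variables $s$ and $t$. Lemma \ref{lemQ} gives
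$$
st\leq0\quad\Longrightarrow\quad(|s|,|t|)\in\{(0,1),(1,0),(1,1)\}.
$$
A staggered bond can be represented by either sign. So a bond adjacent to a staggered one is staggered or eclipsed, and a bond adjacent to an eclipsed one is staggered. By connectedness, if the proposition fails, then no bond is staggered or eclipsed and all the torsions have the same sign. After a reflection they all lie in $(0,60^\circ)$. We assume this and derive a contradiction.

\medskip

\emph{Step 2: a ring of six bonds.} Call a bond \emph{large} if its variable exceeds $1/2$. Its torsion then exceeds $32^\circ$. On $(0,1/2]^2$ we have $Q\leq Q(\frac12,\frac12)<0$, so at each point at most one bond is not large.

Let $x_2x_3$ be a large bond with torsion $\tau$. There are three pairs $(x_1,x_4)$ with $\theta_2=\tau-120^\circ$, and they use each possible $x_1$ and each possible $x_4$ once. For at least one pair, both $x_1x_2$ and $x_3x_4$ are large. We then choose $x_0$ and $x_5$ such that $\theta_1,\theta_3\in(32^\circ,60^\circ)$.

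On this interval, $\tan\arg z(\theta)=3\sin\theta/(4+\cos\theta)$ gives $\theta/2\leq\arg z(\theta)\leq30^\circ$. Moreover $\eta$ is concave and decreasing, with $\eta(60^\circ)=0$ and $0.3<\eta(32^\circ)<0.31$. Let $\alpha=(120^\circ-\theta_1-\theta_3)/56^\circ\in(0,1)$. We obtain
\begin{gather*}
0.6\,\alpha\leq\eta(\theta_1)+\eta(\theta_3)<1,\qquad\big(|z(\theta_1)|-|z(\theta_3)|\big)^2<0.001,\\
0\leq-\theta_2-\arg z(\theta_1)-\arg z(\theta_3)\leq28^\circ(1+\alpha).
\end{gather*}
By \eqref{coord},
$$
|x_0-x_5|^2\leq(1-0.6\,\alpha)^2+0.001+\tfrac{16}3\left(1-\cos\big(28^\circ(1+\alpha)\big)\right).
$$
The right side is convex on $[0,1]$, less than $1.63$ at $0$ and less than $2.52$ at $1$. So $|x_0-x_5|^2<8/3$. Also $x_0\neq x_5$, because $|x_0-x_4|>1$. By Proposition \ref{gap}, $x_0$ and $x_5$ are bonded. Thus $x_0$ and $x_4$ are two neighbours of $x_5$, and equality holds in Lemma \ref{lemQ}.

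\medskip

\emph{Step 3: a descent.} Let $t=s(\tau)\in(1/2,1)$. Then $s(\theta_2)=-\hat t$, where $\hat t=(3-t)/(1+t)\in(1,5/3)$. Step 2 provides another large bond whose variable $s$ satisfies $Q(s,-\hat t)=0$. A direct computation gives
\begin{equation}\label{fact}
Q(t,-\hat t)=\frac{8(1-t)^2(t^2+2t+5)}{(1+t)^2}>0,\qquad\partial_sQ(t,-\hat t)=\frac{2(5-3\hat t)(3+\hat t^2)}{1+\hat t}>0.
\end{equation}
Since $Q$ is convex in $s$, it follows that $s<t$. Repeating the construction, we get a decreasing sequence $(t_k)$ in $(1/2,1)$ with $Q(t_{k+1},-\hat t_k)=0$. Its limit $t\in[1/2,1)$ satisfies $Q(t,-\hat t)=0$, which contradicts the first identity in \eqref{fact}.
\end{proof}

\subsection{The layers}

\begin{proof}[Proof of Theorem \ref{geom}]
We first show that an eclipsed bond propagates along a plane. Let it join $x$ to $y=x+\mathbf e$, and write
$$T(x)=\{\mathbf e,u_1,u_2,u_3\},\qquad T(y)=\{-\mathbf e,v_1,v_2,v_3\},\qquad v_i=u_i+\tfrac23\mathbf e.$$
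We may assume that the vectors $u_i-u_j$ generate $\Lambda$. The other bonds at $x$ and $y$ are staggered. Hence, for $i\neq j$, the points $x'=x+u_i-u_j$ and $y'=y+v_i-v_j=x'+\mathbf e$ belong to $X$. They are at distance $1$, so $T(x')$ contains $\mathbf e$ and $u_j$, and $T(y')$ contains $-\mathbf e$ and $v_j$. A centred regular tetrahedron is determined by two of its vertices. Therefore $T(x')=T(x)$, $T(y')=T(y)$, and $x'y'$ is eclipsed. By induction, the same holds for all the translates of the bond $xy$ by $\Lambda$.

Call $x+\Lambda$ a \emph{layer} if it is contained in $X$, all its points have the same tetrahedron $\{\pm\mathbf e,u_1,u_2,u_3\}$, and the $u_i-u_j$ generate $\Lambda$. After a rotation, a layer exists. This follows from the above if some bond is eclipsed, and from $T(x+u)=-T(x)$ if none is.

If $x+\Lambda$ is a layer, then so is $x+u+\Lambda$ for each $u\in T(x)$. Indeed, if $u=u_i$, the tetrahedron of each point of this set contains $-u_1,-u_2,-u_3$, so it equals $-T(x)$. If $u=\pm\mathbf e$, the vertical bonds leaving the layer are all staggered or all eclipsed, by the first paragraph.

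Since $X$ is connected, it is the union of the layers reached in this way. Consecutive layers differ alternately by $\mathbf e$ and by $\frac13\mathbf e\pm\mathbf w$. This is Definition \ref{defpoly}.
\end{proof}

\begin{corollary}[Stability]\label{stab}
For any $\varepsilon,L>0$ there exist $\delta,C>0$ such that every finite set $X$ satisfies
$$
\#\{x\in X\text{ not $(\varepsilon,L)$-crystalline}\}\leq C\,\#\{x\in X\text{ not $\delta$-regular}\}.
$$
\end{corollary}
\begin{proof}
We claim that there exist $\delta$ and $L'$ such that $x$ is crystalline whenever all the points of $X\cap B(x,L')$ are $\delta$-regular. Otherwise there are sets $X_k\ni0$ in which $0$ is not crystalline, although all the points in $B(0,k)$ are $(1/k)$-regular. A regular point is at distance at least $0.9\,\ell$ from every other point, so a subsequence converges locally. The limit is a tetrahedral network dilated by $\ell$, hence a polytype. Then $0$ is crystalline for large $k$, a contradiction.

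By the same separation, a ball of radius $L'$ contains a bounded number of regular points. The inequality follows.
\end{proof}

\section{Application to Lennard-Jones type interactions with an angular term}\label{secSW}

The site energy \eqref{SW} can be smaller than $-2$, because an extra neighbour close to the cutoff may attract more than it costs. The point is that such a neighbour can only occur near a defect.

\begin{proof}[Proof of Theorem \ref{thSW}]
Since $a<\sqrt{8/3}\,\ell$, we have $E_x=-2$ in a polytype. We prove \eqref{coer}. Corollary \ref{cor} is deduced from it in Section \ref{secend}.

\medskip

\emph{Step 1: separation.} Let $r$ be the minimal distance in $X$. The pair interactions of a point realizing it sum to at least $V(r)-(2a/r+1)^3$. This is positive if $r<r_0$, where $r_0>0$ depends only on $V$. Deleting the point then decreases $E(X)+2\#X$ by at least $2$, since the angular terms are nonnegative. After some deletions we reach an $r_0$-separated set. Each deleted point changes the crystalline character of a bounded number of the remaining points. So it suffices to prove \eqref{coer} for $r_0$-separated sets. In such a set, every point has at most $n_0$ neighbours within distance $a$, with $n_0$ independent of $K$.

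\medskip

\emph{Step 2: truncation.} For $r_1\in(5\ell/4,a)$, let $E'_x$ be given by \eqref{SW} using only the neighbours with $r_j<r_1$. Five unit vectors cannot have all their scalar products equal to $-1/3$. So $\sum_{j<k}W(u_j\cdot u_k)\geq W_5$ for any five of them, with a constant $W_5>0$. Assume that
\begin{equation}\label{Kbig}
K\inf_{(0,r_1)}\chi^2\geq\max\{1,n_0/(2W_5)\}.
\end{equation}
Then $E'_x\geq0$ if there are at least five such neighbours, and $E'_x\geq-3/2$ if there are at most three. If there are four, then $E'_x\geq\frac12\sum V(r_j)+\sum_{j<k}W(u_j\cdot u_k)$. Consequently $E'_x\geq-2$. Moreover, for each $\delta$ there exists $m(\delta)>0$, independent of $r_1$ and $K$, such that $E'_x\geq-2+m(\delta)$ unless $x$ is $\delta$-regular.

\medskip

\emph{Step 3: the remainder.} Fix $\varepsilon_0,L_0$ such that an $(\varepsilon_0,L_0)$-crystalline point has no neighbour at a distance in $[5\ell/4,a]$. Let $\delta_0,C_0$ be given by Corollary \ref{stab}. We have $E_x=E'_x$ at these crystalline points, and $E_x\geq E'_x-n_0\sup_{[r_1,a]}|V|$ at the others. Choose $r_1$ so close to $a$ that
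$$C_0n_0\sup_{[r_1,a]}|V|\leq m(\delta_0)/2,$$
and then choose $K_0$ so that \eqref{Kbig} holds. For $K\geq K_0$ we obtain
$$E(X)+2\#X\geq\frac12\sum_{x\in X}(E'_x+2).$$
Step 2 and Corollary \ref{stab} now give \eqref{coer} for every $\varepsilon$ and $L$.
\end{proof}

\section{Tersoff's energy for silicon and germanium}\label{secTers}

\subsection{Reduction to a problem on the sphere}

Let $\kappa=\beta c^2/d^4$ and
$$
g(t)=\frac{d^4}{c^2}+\frac{(t-h)^2}{1+(t-h)^2/d^2},\qquad y_j=\sum_{k\neq j}f(r_k)\,g(u_j\cdot u_k).
$$
Then $\beta\zeta_j=\kappa y_j$. As usual for bond-order potentials \cite{Abell}, we first minimize over the length of a bond. The function $r\mapsto Ae^{-\lambda r}-b_jBe^{-\mu r}$ has a unique minimum, equal to $-D\varphi(y_j)$, where
$$
\varphi(y)=\left(1+(\kappa y)^n\right)^{-P},\qquad P=\frac{\lambda}{2n(\lambda-\mu)},\qquad D=B\left(1-\frac\mu\lambda\right)\left(\frac{\mu B}{\lambda A}\right)^{\frac{\mu}{\lambda-\mu}}.
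$$
Since $n<1$, the function $\varphi$ is convex and decreasing. Put $y_0=3g(-1/3)$, $g_1=g'(-1/3)$, $w_0=(\kappa y_0)^n$, and
\begin{equation}\label{elle}
\ell=\frac1{\lambda-\mu}\log\frac{\lambda A(1+w_0)^{1/(2n)}}{\mu B},\qquad e_*=-2D\varphi(y_0).
\end{equation}

\begin{table}[!h]
\centering\small
\begin{tabular}{|c|c|c|c|c|c|c|c|}
\hline
 & $\kappa$ & $P$ & $y_0$ & $g_1$ & $w_0$ & $4\varphi(y_0)$ & $\ell$\\ \hline
Si & 0.160284 & 2.10627 & 0.210507 & 0.529551 & 0.069368 & 3.47304 & 2.3521\\
Ge & 0.170173 & 2.18335 & 0.033409 & 0.210994 & 0.020044 & 3.83038 & 2.4494\\ \hline
\end{tabular}
\caption{Derived constants, up to one unit of the last digit.}
\label{const}
\end{table}

By Table \ref{const}, in both cases
\begin{equation}\label{ranges}
\ell<R\qquad\text{and}\qquad\tfrac54\,\ell<S<\sqrt{8/3}\,\ell.
\end{equation}
In particular $E_x=e_*$ in a polytype of bond length $\ell$. The key inequality is the following.

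\begin{prop}\label{sphere}
For unit vectors $u_1,\dots,u_N$ of $\R^3$, not necessarily distinct, let
$$y_j=\sum_{k\neq j}g(u_j\cdot u_k),\qquad\Gamma=\sum_{j=1}^N\varphi(y_j).$$
If $N\neq4$, then $\Gamma\leq4\varphi(y_0)-0.003$. If $N=4$, then $\Gamma\leq4\varphi(y_0)$, with equality only for a regular tetrahedron.
\end{prop}

The case $N\leq3$ is clear, since $\varphi\leq1$. For larger $N$, a lower bound on the average of the $y_j$ is not enough: $\varphi$ is convex, so unequal bonds are favoured.

\subsection{Four neighbours}

\begin{proof}[Proof of Proposition \ref{sphere} for $N=4$]
On $[-1,1]$ we have $v:=(t-h)^2/d^2<0.01$. Hence
$$g''=\frac{2(1-3v)}{(1+v)^3}>0,\qquad gg''\geq\frac{1-3v}2\,(g')^2\geq(1-n)(g')^2.$$
So $g$ is strictly convex and $g^n$ is convex. Let $U=u_1+\dots+u_4$ and $s_j=u_j\cdot U$. The mean of the three numbers $u_j\cdot u_k$, $k\neq j$, is $(s_j-1)/3$. By the two convexity properties,
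\begin{equation}\label{jensen}
(\kappa y_j)^n\geq\left(3\kappa\,g\Big(\frac{s_j-1}3\Big)\right)^n\geq w_0+\omega s_j,\qquad\omega:=\frac{nw_0g_1}{y_0}.
\end{equation}
Let $F(w)=(1+w)^{-P}$, $k_1=-F'(w_0)$ and $k_2=(1-F(w_0)-k_1w_0)/w_0^2>0$. Since $F'''<0$,
$$F(w_0+t)\leq F(w_0)-k_1t+k_2t^2\qquad\text{for all }t\geq-w_0.$$
For $t\leq-w_0$ the right side is at least $1$. As $F$ is decreasing and $\varphi\leq1$, \eqref{jensen} gives in all cases
$$\varphi(y_j)\leq\varphi(y_0)-k_1\omega s_j+k_2\omega^2s_j^2.$$
Now $\sum s_j=|U|^2$ and $\sum s_j^2\leq4|U|^2$, so
$$\Gamma\leq4\varphi(y_0)-\omega(k_1-4k_2\omega)|U|^2.$$
For silicon, $k_1>1.7$, $k_2<2.8$ and $0<\omega<0.14$. For germanium, $k_1>2$, $k_2\leq P(P+1)/2<3.5$ and $0<\omega<0.1$. In both cases $k_1>4k_2\omega$, and the inequality is proved. Equality forces $U=0$ and equality in \eqref{jensen}. By strict convexity of $g$, all the scalar products are then $-1/3$.
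\end{proof}

\subsection{Five or more neighbours}

As in the linear programming bounds on the sphere \cite{DGS,CK}, we bound $g$ from below by a positive definite polynomial. Let
$$q(t)=g(-\tfrac13)+g_1(t+\tfrac13)+0.985\,(t+\tfrac13)^2.$$
With $x=t-h$ and $x_0=-\frac13-h$, we have the identity
$$
\frac{g(t)-g(-\frac13)-g_1(t+\frac13)}{(t+\frac13)^2}=\frac{d^4(d^2-2xx_0-x_0^2)}{(d^2+x^2)(d^2+x_0^2)^2}.
$$
On $[-1,1]$ we have $|x|<1.6$, and moreover $0<x_0<0.27$ and $d^2>244$. So the right side is at least $1-(x^2+2|x|x_0+3x_0^2)/d^2>0.985$, and $g\geq q$.

We can write $q(t)=q_0+a_1t+0.985\,(t^2-\frac13)$ with $a_1>0$. Since $(u\cdot v)^2-\frac13$ is the scalar product of $u\otimes u-\frac13I$ and $v\otimes v-\frac13I$, there is a map $\Psi$ from $\mathbb S^2$ to a Euclidean space such that
\begin{equation}\label{psd}
q(u\cdot v)=q_0+\langle\Psi(u),\Psi(v)\rangle,\qquad|\Psi(u)|^2=q_1-q_0,\qquad q_1:=q(1).
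\end{equation}
Numerically, $(q_0,q_1)\approx(0.684464,\,2.52735)$ for silicon and $(0.519245,\,2.04357)$ for germanium. We define
$$p(y)=\frac{q_0}{y+q_1},\qquad H(y)=\frac{\varphi(y)}{p(y)}.$$
The next lemma says that a bond occupies a share $p(y_j)$ of the sphere. It is sharp for the tetrahedron, as $p(y_0)=1/4$. The weights are chosen as in the derivation of the Caro-Wei bound from the Motzkin-Straus theorem \cite{MoS}.

\begin{lemma}\label{share}
We have $\sum_jp(y_j)\leq1$, and $H$ is decreasing on $[0,\infty)$.
\end{lemma}
\begin{proof}
Let $p_j=p(y_j)$. We use \eqref{psd}, then $q\leq g$, and then $g\geq0$ together with $2p_jp_k\leq p_j^2+p_k^2$:
$$
q_0\Big(\sum_jp_j\Big)^2\leq q_1\sum_jp_j^2+\sum_{j\neq k}p_jp_k\,g(u_j\cdot u_k)\leq\sum_jp_j^2(q_1+y_j)=q_0\sum_jp_j.
$$
Next, $H'(y)<0$ is equivalent to $\kappa^{-n}y^{1-n}<(Pn-1)y+Pnq_1$. The left side is concave, so it lies below its tangent at $y=1.7$. This tangent is below $0.60\,y+3.73$ for silicon and $0.63\,y+3.29$ for germanium. The right side is above $0.65\,y+4.1$ and $0.65\,y+3.37$ respectively.
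\end{proof}

Since $\Gamma=\sum p(y_j)H(y_j)$ and $H(y_0)=4\varphi(y_0)$, only bonds with $y_j<y_0$ could beat the tetrahedron. We now show that they force the other $y_j$ to be large.

\begin{lemma}\label{constr}
Let $N\geq5$. For silicon,
$$
\sqrt{y_1}+\sqrt{y_2}\geq0.38,\qquad\sqrt{y_1}+\sqrt{y_2}+\sqrt{y_3}\geq1.58,\qquad y_1+y_2+y_3+y_4\geq3.11.
$$
For germanium, the last two inequalities hold with $0.62$ and $1.82$.
\end{lemma}
\begin{proof}
Since $g(t)\geq0.99\,(t-h)^2$, the vector $(u_j\cdot u_k-h)_{k\leq5,\,k\neq j}$ has norm at most $\sqrt{y_j/0.99}$. Expanding the squares and using the Cauchy-Schwarz inequality for each $j$, we get
\begin{align*}
0&\leq\left|u_1+u_2+\tfrac13(u_3+u_4+u_5)\right|^2\leq3+6h+\sqrt{7/3}\,\sum_{j\leq2}\sqrt{y_j/0.99},\\
0&\leq\left|u_1+u_2+u_3+\tfrac12(u_4+u_5)\right|^2\leq4+12h+2\sum_{j\leq3}\sqrt{y_j/0.99}.
\end{align*}
This gives the inequalities for the square roots. With $Z=\sum_{j\leq4}\Psi(u_j)$, \eqref{psd} gives
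$$
\sum_{j\leq4}y_j\geq\sum_{j\leq4}\ \sum_{k\leq5,\,k\neq j}q(u_j\cdot u_k)=20q_0-4q_1+|Z|^2+\langle Z,\Psi(u_5)\rangle\geq\frac{81q_0-17q_1}4.
$$
The last number exceeds $3.11$ for silicon and $1.82$ for germanium.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sphere} for $N\geq5$]
Order the vectors so that $y_1\leq y_2\leq\dots$. Suppose that $y_j\geq m_j$ for $j\leq4$, where $0\leq m_1\leq\dots\leq m_4$. By Lemma \ref{share},
$$
\Gamma\leq H(m_4)+\sum_{j\leq3}p(y_j)\big(H(y_j)-H(m_4)\big)\leq M:=\sum_{j\leq3}\varphi(m_j)+H(m_4)\Big(1-\sum_{j\leq3}p(m_j)\Big).
$$
For silicon we distinguish six cases according to the values of $y_1$ and $y_2$. By Lemma \ref{constr} and the ordering,
\begin{align*}
\sqrt{y_2}&\geq\max\left\{0.38-\sqrt{y_1},\ 0.19\right\},\\
\sqrt{y_3}&\geq\max\left\{1.58-\sqrt{y_1}-\sqrt{y_2},\ \tfrac12(1.58-\sqrt{y_1}),\ \tfrac13\,1.58\right\},\\
y_4&\geq\max\left\{\tfrac12(3.11-y_1-y_2),\ \tfrac13(3.11-y_1),\ \tfrac14\,3.11\right\}.
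\end{align*}
These inequalities give the bounds $m_j$ in the first six rows of Table \ref{cases}. For germanium one case suffices, since $y_3\geq(0.62/3)^2$ and $y_4\geq1.82/4$. In every row, $M\leq4\varphi(y_0)-0.003$.
\end{proof}

\begin{table}[!h]
\centering\small
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$y_1$ & $y_2$ & $(m_1,m_2,m_3,m_4)$ & $\sum\varphi(m_j)\leq$ & $\sum p(m_j)\geq$ & $H(m_4)\leq$ & $M\leq$\\ \hline
$\leq0.015$ & $\leq0.2$ & $(0,0.066,1.02,1.43)$ & 2.5792 & 0.7276 & 3.2553 & 3.466\\
$\leq0.015$ & $\geq0.2$ & $(0,0.2,0.53,1.02)$ & 2.6270 & 0.7456 & 3.2928 & 3.465\\
$[0.015,0.05]$ & $\leq0.2$ & $(0.015,0.036,0.82,1.43)$ & 2.6249 & 0.7407 & 3.2553 & 3.470\\
$[0.015,0.05]$ & $\geq0.2$ & $(0.015,0.2,0.45,1.02)$ & 2.6336 & 0.7500 & 3.2928 & 3.457\\
$\geq0.05$ & $\leq0.2$ & $(0.05,0.05,0.47,1.35)$ & 2.6813 & 0.7594 & 3.2618 & 3.467\\
$\geq0.05$ & $\geq0.2$ & $(0.05,0.2,0.27,0.77)$ & 2.6706 & 0.7611 & 3.3245 & 3.465\\ \hline
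\multicolumn{2}{|c|}{germanium} & $(0,0,0.04,0.45)$ & 2.9517 & 0.7573 & 3.5853 & 3.822\\ \hline
\end{tabular}
\caption{Bounds for $\Gamma$ when $N\geq5$. The sums run over $j\leq3$.}
\label{cases}
\end{table}

\subsection{The site energy}

\begin{prop}\label{site}
Every point of every finite set satisfies $E_x\geq e_*$. For each $\delta$ there exists $m(\delta)>0$ such that $E_x\geq e_*+m(\delta)$ unless $x$ is $\delta$-regular.
\end{prop}
\begin{proof}
We interpret the numbers $f_j=f(r_j)\in[0,1]$ as probabilities. Let $J$ be the random set of neighbours which contains each $j$ independently with probability $f_j$. Let $\Gamma(J)$ be the quantity of Proposition \ref{sphere} for the vectors $(u_j)_{j\in J}$. Conditionally on $j\in J$, the mean of $\sum_{k\in J\setminus\{j\}}g(u_j\cdot u_k)$ is $y_j=\sum_{k\neq j}f_kg(u_j\cdot u_k)$. By the minimization in $r$, Jensen's inequality and Proposition \ref{sphere},
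\begin{equation}\label{chain}
E_x\geq-\frac D2\sum_jf_j\varphi(y_j)\geq-\frac D2\,\mathbb E\,\Gamma(J)\geq e_*.
\end{equation}

Consider now a sequence of environments with $E_x\to e_*$. We must show that $x$ is eventually $\delta$-regular. By Proposition \ref{sphere}, $\mathbb P(\#J=4)\to1$. Therefore
$$
\exp\Big(-2\sum_j\min\{f_j,1-f_j\}\Big)\geq\prod_j(1-2f_j)=\mathbb E(-1)^{\#J}\longrightarrow1,
$$
and $\sum_j\min\{f_j,1-f_j\}\to0$. So $J$ equals $J_0=\{j:f_j>1/2\}$ with probability tending to $1$. It follows that eventually $\#J_0=4$, and that $\Gamma(J_0)\to4\varphi(y_0)$. By compactness, the four directions approach the set of regular tetrahedra.

The other weights $f_j$ have a sum tending to $0$. By \eqref{ranges}, the corresponding neighbours are eventually farther than $5\ell/4$. For $j\in J_0$ we get $f_j\to1$ and $y_j\to y_0$. The first inequality in \eqref{chain} is asymptotically an equality, so $r_j\to\ell$ for these four neighbours.
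\end{proof}

\subsection{Proof of the main results}\label{secend}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{ranges}, $E_x=e_*$ in a polytype. Given $\varepsilon$ and $L$, take $\delta$ and $C$ from Corollary \ref{stab}. Summing Proposition \ref{site} over $x\in X$ gives \eqref{coer} with $\gamma=m(\delta)/C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use only \eqref{coer}, the value of $E_x$ in a polytype and the finite range. So the proof also applies to Theorem \ref{thSW}.

1. Apply \eqref{coer} to the intersection of a periodic configuration with a large cube. In the limit, the energy per atom is at least $e_*$ plus $\gamma$ times the proportion of points which are not $(\varepsilon,L)$-crystalline. If it equals $e_*$, then by periodicity every point is crystalline, for all $\varepsilon$ and $L$. The configuration is then a dilated tetrahedral network, and Theorem \ref{geom} applies. The converse is clear.

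2. For the upper bound, take $N$ points of cubic diamond closest to the origin. All but $O(N^{2/3})$ of them have $E_x=e_*$, and the other site energies are bounded.

For the lower bound, take $\varepsilon=\ell/10$ and $L=40\ell$. By \eqref{coer}, we may assume that at least $N/2$ points are crystalline. Tile $\R^3$ by cubes of side $10\ell$, and let $\mathcal C$ be the family of cubes containing a crystalline point. Each of them contains a bounded number of points, so $\#\mathcal C$ is at least a constant times $N$. Every point of $\R^3$ is within $2\ell$ of any given polytype. Hence every cube sharing a face with a cube of $\mathcal C$ contains a point of $X$. By the discrete isoperimetric inequality, at least a constant times $N^{2/3}$ of these cubes do not belong to $\mathcal C$. Their points are not crystalline, and we conclude by \eqref{coer}.

3. This follows directly from \eqref{coer}.
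\end{proof}

\end{document}
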